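\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Diophantine nilflows without mixing time-changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every step $s\geq 2$, Diophantine nilflows all of whose smooth time-changes are measurably trivial, and hence not weakly mixing. This answers two questions of Avila, Forni and Ulcigrai in the negative. On the five-dimensional Heisenberg nilmanifold the examples are dense, and their Diophantine exponent can be taken arbitrarily close to the optimal one. The proof rests on an estimate for ergodic integrals, which resembles a quantitative Mautner Phenomenon. We also determine, in every dimension, which Diophantine Heisenberg nilflows admit a mixing smooth time-change.
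\end{abstract}

\maketitle

\section{Introduction}

This paper is about time-changes of nilflows, that is, flows which follow the orbits of a one-parameter subgroup on a compact nilmanifold with smoothly varying speed. A nilflow is never weakly mixing, because it factors over a linear flow on a torus. For Diophantine flows on the torus itself a change of speed does not help: by Kolmogorov's theorem \cite{Kol}, every smooth time-change is trivial. In step at least $2$, however, the nilflow is parabolic, and Flaminio and Forni \cite{FF} found infinitely many obstructions to the smooth triviality of a time-change. One therefore expects typical smooth time-changes to be mixing, as those of the horocycle flow are \cite{Mar}.

Several results support this expectation. For every minimal nilflow on a three-dimensional Heisenberg nilmanifold, Avila, Forni and Ulcigrai \cite{AFU} found a dense subspace of time-changes in which mixing is equivalent to not being smoothly trivial. They asked whether their theorem extends to $2$-step nilmanifolds on more generators, and to every step $s\geq 3$ \cite[\S2.3, Questions b) and c)]{AFU}. Forni and Kanigowski \cite{FK} obtained rates of mixing in dimension three, and Ravotti \cite{Rav2} proved density of mixing time-changes for quasi-abelian filiform nilflows. The most general result is due to Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}: for any minimal nilflow of step at least $2$, each time-change in a dense class is either mixing or measurably trivial. It does not tell which alternative occurs, and their Problem 2 asks for a description of the trivial time-changes.

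Here we show that the mixing alternative may never occur. In every step $s\geq2$ there are Diophantine nilflows for which \emph{all} smooth time-changes are measurably trivial (Theorem \ref{thm:main}). Both questions above thus have a negative answer, and Kolmogorov's theorem has a measurable analogue for some parabolic flows. As far as we know, no such nilflow was known before. For Heisenberg nilflows of any dimension we identify the exact arithmetic condition responsible for this behaviour (Theorem \ref{thm:class}).

The mechanism resembles the one that usually produces mixing. In his work on perturbations of unipotent flows, Ravotti \cite{Rav} uses a Heisenberg triple $\{X,W,Z\}$ in the following way. The flow of $X$ shears segments of length $1/t$ in direction $W$ into unit segments in direction $Z$, and this forces invariant functions to be $Z$-invariant (Mautner Phenomenon). We work at finite time, on an ergodic integral of length $t$ with a smooth cut-off. The same shearing formula tells us which displacements leave such an integral almost unchanged. If one of them is a lattice vector, it acts on the nilmanifold as a translation along $Z$, by an amount that depends on the point. The integral is then almost invariant under a central translation. If it has zero average in direction $Z$, it must be negligible outside a small set. When this happens at all scales, the integrals add up to a measurable transfer function.

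In \S\ref{s:prelim} and \S\ref{s:trivial} we state the results, and in \S\ref{s:push} we compute the shearing. Theorem \ref{thm:main} is proved in \S\ref{s:proof}, except for the construction of frequencies with almost optimal exponent, which is deferred to \S\ref{s:constr}. Our constructions of frequencies are variants of Khintchine's construction of singular vectors \cite{Khi} (see also \cite{KMW}); the difficulty is to keep them Diophantine. Theorem \ref{thm:class} is proved in \S\ref{s:class}.

\section{Preliminaries}\label{s:prelim}

Let $G$ be a connected, simply connected nilpotent Lie group, $\Gamma$ a lattice, and $\mu$ the Haar probability measure on $M=\Gamma\backslash G$. We fix a Euclidean norm on the Lie algebra $\mathfrak g$ and regard each $X\in\mathfrak g$ as a vector field on $M$, with flow $\varphi^X_t(\Gamma g)=\Gamma g\exp(tX)$. Identify $\mathfrak g/[\mathfrak g,\mathfrak g]$ with $\R^{d_1}$ so that $\Gamma$ projects onto $\Z^{d_1}$, and let $\overline X$ be the image of $X$. The nilflow is minimal if and only if it is uniquely ergodic, if and only if the coordinates of $\overline X$ are rationally independent \cite{AGH}. We call $X$ \emph{Diophantine of exponent $\kappa$} if, for some $c>0$,
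\[
|\langle l,\overline X\rangle|\geq c\,|l|^{-(d_1-1)-\kappa}\qquad\text{for all } l\in\Z^{d_1}\setminus\{0\}.
\]
For each $\kappa>0$ this holds for almost every $X$, and for $\kappa<0$ it never holds. We write $e(z)=e^{2\pi i z}$, and $|\theta|_{\T}$ for the distance from $\theta$ to $\Z$. Smooth means $C^\infty$, and the constants $c,C$ may change from line to line.

A smooth function $\alpha>0$ defines a \emph{time-change}, namely the flow $\{\widetilde h_t\}_{t\in\R}$ generated by $X/\alpha$. It preserves $\alpha\mu$. Set $S_tf=\int_0^tf\circ\varphi^X_\tau\diff\tau$.

\begin{defin}
A function $f$ is a \emph{measurable} (resp.\ \emph{smooth}) \emph{coboundary} if there is a measurable (resp.\ smooth) function $u$ such that $S_tf=u\circ\varphi^X_t-u$ for all $t$, on an invariant set of full measure. The time-change is \emph{measurably} (resp.\ \emph{smoothly}) \emph{trivial} if $\alpha-\int\alpha\diff\mu$ is such a coboundary.
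\end{defin}

In this case, with $\bar\alpha=\int\alpha\diff\mu$, the map $x\mapsto\varphi^X_{u(x)/\bar\alpha}(x)$ is an isomorphism between $\widetilde h_t$ and $\varphi^X_{t/\bar\alpha}$, see \cite[\S9]{Kat}. So a measurably trivial time-change is not weakly mixing.

Let $V=\R^{2n}$, with the symplectic form $\omega(v,v')=\sum_{i\leq n}(v_iv'_{n+i}-v_{n+i}v'_i)=\langle Jv,v'\rangle$. The Heisenberg group is $V\times\R$ with the product
\[
(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12\omega(v,v')\big).
\]
Put $\nu(m)=\frac12\sum_{i\leq n}m_im_{n+i}$ and $\Gamma=\{(m,z):m\in\Z^{2n},\ z\in\nu(m)+\Z\}$. The quotient $M_n$ has dimension $2n+1$. The central field $Z$ generates a circle action of period $1$, and we denote by $C^\infty_k$ the space of smooth functions with $f\circ\varphi^Z_z=e(kz)f$. For $X\in V\setminus\{0\}$, the flows of $X+cZ$ and of $X$ are conjugate by a translation, so we only consider generators $X\in V$.

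Our main result is the following.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] For every $s\geq2$ there is a Diophantine nilflow, on a nilmanifold of step $s$, all of whose smooth time-changes are measurably trivial.
\item[(b)] On $M_2$, for every $\kappa>0$, the generators $X\in\R^4$ which have this property and are Diophantine of exponent $\kappa$ form a dense set of Hausdorff dimension at least $3$.
\end{enumerate}
None of these nilflows has a weakly mixing smooth time-change.
\end{thm}

On $M_n$ the relevant arithmetic condition is expressed by the norms
\[
\|m\|_t=\max\big\{|m|/t,\ \dist(m,\R X),\ t\,|\omega(m,X)|\big\},\qquad m\in V,\ t\geq1 .
\]

\begin{defin}\label{def:ss}
A vector $X\in V\setminus\{0\}$ is \emph{strongly singular} if there is $c>0$ such that, for all large $t$, some $m\in\Z^{2n}\setminus\{0\}$ satisfies $\|m\|_t\leq t^{-c}$.
\end{defin}

This property and the Diophantine exponent are invariant under scaling and under $\mathrm{Sp}(2n,\Z)$. On $M_n$ we will always assume $|X|=1$.

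\begin{remark}
Consider the symplectic maps which contract $X$ by a factor $t$, dilate $JX$ by the same factor, and fix the orthogonal complement of these two vectors. In the spirit of Dani \cite{Dani}, Definition \ref{def:ss} says that the orbit of $\Z^{2n}$ under these maps diverges at a linear rate in $\log t$. This is not the classical notion of singular vector. Orbits in spaces of symplectic lattices were used to bound ergodic integrals and theta sums in \cite{FF2,CF,MW}. For $n=1$ no irrational direction has a divergent orbit, which explains why Theorem \ref{thm:main} is compatible with \cite{AFU}.
\end{remark}

\section{Trivial time-changes and cocycle effectiveness}\label{s:trivial}

The theorem of \cite{AFU} depends on \emph{cocycle effectiveness}: in dimension three, a measurable solution of the cohomological equation gives rise to a smooth one. For our examples this fails completely.

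\begin{cor}\label{cor}
For each nilflow in Theorem \ref{thm:main}, every smooth function of zero average is a measurable coboundary, while the smooth coboundaries lie in a closed subspace of infinite codimension. Every dense subspace of $C^\infty(M)$ contains a positive function whose time-change is neither smoothly trivial nor weakly mixing.
\end{cor}

\begin{proof}
For the first claim, apply Theorem \ref{thm:main} to $\alpha=1+\eps f$ with $f$ real. By \cite{FF}, for a minimal nilflow of step at least $2$ the distributions $D$ with $XD=0$ form a space of infinite dimension, and they vanish on smooth coboundaries. Choose such a $D\neq0$ with $D(1)=0$. The set $\{\alpha>0:D(\alpha)\neq0\}$ is open and non-empty, and none of its elements gives a smoothly trivial time-change.
\end{proof}

The same proof works if time-changes are written as $\alpha X$, as in \cite{AFU}. Hence no choice of the dense subspace makes the theorem of \cite{AFU} true for these flows. Moreover, invariant distributions cannot provide a general answer to Problem 2 of \cite{AFRU}. For Heisenberg nilflows, our examples turn out to be the only ones.

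\begin{thm}\label{thm:class}
Let $n\geq1$ and let $X\in V$ generate a minimal nilflow on $M_n$.
\begin{enumerate}
\item[(a)] All smooth time-changes are measurably trivial if and only if $X$ is Diophantine and strongly singular. Otherwise, the measurably trivial ones form a meagre set in the $C^\infty$ topology.
\item[(b)] If $X$ is not strongly singular, there is $f\in C_1^\infty$ such that the time-change given by $\alpha=1+\eps\re f$ is mixing for all small $\eps>0$.
\end{enumerate}
In particular, a Diophantine nilflow on $M_n$ has a mixing smooth time-change if and only if it is not strongly singular.
\end{thm}

The proof occupies \S\ref{s:class}.

\begin{remark}
We do not obtain such a characterization on other nilmanifolds, and the examples in Theorem \ref{thm:main}(a) have a large exponent. When $X$ is not strongly singular, we do not claim that every non-trivial time-change is mixing.
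\end{remark}

\section{Push-forwards and smoothed ergodic integrals}\label{s:push}

In this section $M=M_n$. For $v\in V$, the group law gives
\begin{equation}\label{eq:shear}
\varphi^X_t\circ\varphi^v_r=\varphi^Z_{rt\omega(v,X)}\circ\varphi^v_r\circ\varphi^X_t,\qquad\text{hence}\qquad(\varphi^X_t)_*v=v+t\,\omega(v,X)Z .
\end{equation}
If $m\in\Z^{2n}$ and $x=\Gamma(v,z)$, then $(v,z)(m,0)=(m,\nu(m))\,(v,z)\,(0,\omega(v,m)-\nu(m))$. Therefore
\begin{equation}\label{eq:lattice}
\varphi^m_1(x)=\varphi^Z_{\theta_m(x)}(x),\qquad\text{where}\quad\theta_m(x)=\omega(v,m)-\nu(m)\in\R/\Z .
\end{equation}
The functions $e(\theta_m)$ are orthonormal. For $m\neq0$ and $k\neq0$, the function $k\theta_m$ is uniformly distributed in $\R/\Z$.

For $\chi\in C_c^\infty(\R)$ we define, on any nilmanifold,
\[
I^\chi_tf=\int_\R\chi(\tau/t)\,f\circ\varphi^X_\tau\diff\tau .
\]
The next lemma shows that $\|m\|_t$ measures how fast $I^\chi_tf$ varies in direction $m$. Here $m^N$ is the $N$-th power of the vector field $m$.

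\begin{lemma}\label{lem:deriv}
For all $m\in V$, $t\geq1$ and $N\geq0$ we have
$\|m^NI^\chi_tf\|_\infty\leq C_{N,\chi}\,t\,\|m\|_t^N\,\|f\|_{C^N}$.
\end{lemma}

\begin{proof}
Write $m=qX+w$ with $w\perp X$, so that $|q|\leq|m|$ and $|w|=\dist(m,\R X)$. We integrate by parts for the $X$-component and use \eqref{eq:shear} for $w$. With $\chi_1(\tau)=\tau\chi(\tau)$, this gives
\[
m\,I^\chi_tf=-\frac qt\,I^{\chi'}_tf+I^\chi_t(wf)+t\,\omega(m,X)\,I^{\chi_1}_t(Zf).
\]
Each term is again a smoothed integral and carries a factor of size at most $\|m\|_t$. Iterate $N$ times and use $|I^\chi_tf|\leq t\|\chi\|_1\|f\|_\infty$.
\end{proof}

\section{Triviality and absence of mixing}\label{s:proof}

Fix a smooth $\eta\colon\R\to\R$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. In this section $\chi(\tau)=\eta(\tau)-\eta(2\tau)$, which is supported in $[\frac12,2]$, and $I_t=I_t^\chi$.

\begin{lemma}\label{lem:cob}
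Consider a minimal nilflow and a smooth $f$ of zero average. If there is $c>0$ such that $\mu(|I_tf|>t^{-c})\leq t^{-c}$ for all large $t$, then $f$ is a measurable coboundary.
\end{lemma}

\begin{proof}
Let $u_j=-\int_0^\infty\eta(2^{-j}\tau)f\circ\varphi^X_\tau\diff\tau$. Then $u_j-u_{j-1}=-I_{2^j}f$, so by the Borel--Cantelli Lemma $u_j$ converges almost everywhere to a finite limit $u$. Moreover $Xu_j=f+2^{-j}I^{\eta'}_{2^j}f$, which tends to $f$ uniformly by unique ergodicity. Thus $u_j\circ\varphi^X_t-u_j\to S_tf$ at every point, for every $t$. The set where $u_j$ converges is therefore invariant, and on it $u\circ\varphi^X_t-u=S_tf$.
\end{proof}

We first treat $M_n$. The estimate resembling a quantitative Mautner Phenomenon reads as follows.

\begin{lemma}\label{lem:mautner}
If $f\in C^\infty_k$ and $m\in\Z^{2n}$, then for all $N\geq0$, $t\geq 1$ and $x\in M_n$
\[
|k\theta_m(x)|_\T^N\,|I_tf(x)|\leq C_N\,t\,\|m\|_t^N\,\|f\|_{C^N}.
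\]
\end{lemma}

\begin{proof}
The function $F=I_tf$ belongs to $C_k^\infty$, so \eqref{eq:lattice} gives $F(\varphi^m_jx)=e(jk\theta_m(x))F(x)$ for $j\in\Z$. The $N$-th finite difference of this sequence at $j=0$ is $(e(k\theta_m(x))-1)^NF(x)$, and it is bounded by $\|m^NF\|_\infty$. We conclude by Lemma \ref{lem:deriv} and the inequality $|e(\theta)-1|\geq4|\theta|_\T$.
\end{proof}

\begin{prop}\label{prop:heis}
If $X\in V$ is Diophantine and strongly singular, then every smooth function of zero average on $M_n$ is a measurable coboundary.
\end{prop}

\begin{proof}
Write $f=\sum_kf_k$ with $f_k\in C^\infty_k$. The term $f_0$ is a function on the torus, so it is a smooth coboundary by the Diophantine condition. We may thus assume $f_0=0$. For large $t$ choose $m\neq0$ with $\|m\|_t\leq t^{-c}$. The set
\[
\bigcup_{k\geq1}\big\{x:|k\theta_m(x)|_\T\leq k^{-2}t^{-c/2}\big\}
\]
has measure at most $4t^{-c/2}$. Outside it, Lemma \ref{lem:mautner} gives
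\[
|I_tf|\leq C_N\,t^{1-Nc/2}\sum_{k\neq0}|k|^{2N}\|f_k\|_{C^N},
\]
and the series converges because $f$ is smooth. Take $N\geq4/c$ and apply Lemma \ref{lem:cob}.
\end{proof}

\begin{prop}\label{prop:exist}
For every $\kappa>0$, the vectors $X\in\R^4$ which are strongly singular and Diophantine of exponent $\kappa$ form a dense set of Hausdorff dimension at least $3$.
\end{prop}

We prove Proposition \ref{prop:exist} in \S\ref{s:constr}. In higher step, the role of the lattice vector $m$ is played by a rational abelian ideal.

\begin{prop}\label{prop:ideal}
Let $X$ be Diophantine, on a nilmanifold of dimension at most $d$ and step at most $s$. Assume that for all large $t$ there is an abelian ideal $\mathfrak b\subset\mathfrak g$, spanned by elements of $\log\Gamma$ of length at most $t^{1/(8d)}$, with $\dist(X,\mathfrak b)\leq t^{-s-2}$. Then every smooth function $f$ of zero average is a measurable coboundary.
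\end{prop}

\begin{proof}
We argue by induction on the step, the case of a torus being classical. Let $\mathfrak z'\supset\mathfrak z$ be the last two non-zero terms of the lower central series. The hypotheses pass to the quotient by $\exp\mathfrak z$, so we may assume that $f$ has zero average on the orbits of $\exp\mathfrak z$. Replacing $\mathfrak b$ with $\mathfrak b+\mathfrak z$, we may also assume $\mathfrak z\subset\mathfrak b$.

Let $L^*\subset\mathfrak b^*$ be the dual of the lattice $\mathfrak b\cap\log\Gamma$. For $R\geq1$ it has at most $(3R)^dt^{1/8}$ elements of norm at most $R$, since each is determined by its integer values on a short basis of $\mathfrak b$. Fix a compact set $K\subset G$ which projects onto $M$. For $g\in K$ we expand
\[
f(\Gamma\exp(Y)g)=\sum_{\xi\in L^*}c_\xi(g)\,e(\xi(Y)),\qquad Y\in\mathfrak b .
\]
Then $|c_\xi(g)|\leq C_N(1+|\xi|)^{-N}$ for every $N$, uniformly in $t$ and $g$, and $c_\xi=0$ if $\xi|_{\mathfrak z}=0$.

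Let $X'\in\mathfrak b$ satisfy $|X-X'|\leq t^{-s-2}$. By the Baker--Campbell--Hausdorff formula, the orbits of a point under $X$ and $X'$ stay within distance $O(t^{-2})$ up to time $2t$. Since $\varphi^{X'}_\tau(\Gamma g)=\Gamma\exp(\tau\Ad_gX')g$, we obtain
\begin{equation}\label{eq:fourier}
I_tf(\Gamma g)=t\sum_{\xi\in L^*}c_\xi(g)\int\chi(\tau)\,e\big(t\tau\,\xi(\Ad_gX')\big)\diff\tau+O(t^{-1}).
\end{equation}
Let $R=t^c$, where $0<c\leq1/(8d)$ is small. The terms with $|\xi|>R$ contribute $O(t^{-1})$.

Suppose $|\xi|\leq R$ and $\xi|_{\mathfrak z}\neq0$. For some $W$ in a fixed rational basis of $\mathfrak z'$, the linear form $\xi([W,\cdot\,])$ is non-zero. It vanishes on $[\mathfrak g,\mathfrak g]$, it is rational with bounded denominators, and its norm is $O(R)$. If $c$ is small enough, the Diophantine condition therefore gives $|\xi([W,X'])|\geq t^{-1/8}$. As $[W,X']$ is central, we have the shearing identity
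\[
\xi\big(\Ad_{g\exp(rW)}X'\big)=\xi(\Ad_gX')+r\,\xi([W,X']).
\]
By Fubini's Theorem, the set $\{g\in K:|\xi(\Ad_gX')|\leq t^{-1/2}\}$ has measure $O(t^{-3/8})$. The union of these sets over all such $\xi$ has measure $O(t^{-1/8})$. Outside it, the corresponding integrals in \eqref{eq:fourier} decay faster than any power of $t$, so $I_tf=O(t^{-1})$. Lemma \ref{lem:cob} concludes the proof.
\end{proof}

To apply this criterion we need two families of abelian ideals, which approximate $X$ in turn. Alternating approximations of this kind appear in Fayad's construction \cite{Fay} of mixing time-changes of Liouville flows on $\T^3$; here they have the opposite effect.

\begin{prop}\label{prop:step}
For every $s\geq2$ there are a nilmanifold of step $s$ and a generator $X$ which satisfy the hypotheses of Proposition \ref{prop:ideal}.
\end{prop}

\begin{proof}
Let $\mathfrak f$ be the filiform algebra with basis $Y_0,\dots,Y_s$ and non-zero brackets $[Y_0,Y_i]=Y_{i+1}$ for $1\leq i<s$. Grade it by $\mathfrak f_1=\R Y_0+\R Y_1$ and $\mathfrak f_i=\R Y_i$ for $i\geq2$. Let $A_i=\bigwedge^i\R^s\otimes\bigwedge^i\R^s$. Taking the wedge product in both factors makes $\bigoplus_iA_i$ a \emph{commutative} algebra, because the signs cancel. Hence
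\[
\mathfrak g=\bigoplus_{i=1}^s\mathfrak f_i\otimes A_i,\qquad[Y\otimes p,\,Y'\otimes p']=[Y,Y']\otimes pp',
\]
is a Lie algebra. It is generated by $\mathfrak f_1\otimes\R^s\otimes\R^s$, has step $s$, and has integer structure constants. By Malcev's criterion there is a lattice $\Gamma$ such that $\log\Gamma$ consists of rational vectors and contains a fixed multiple of every integer vector. For $a\in\Z^s\setminus\{0\}$, the subspace
\[
\textstyle\bigoplus_i\mathfrak f_i\otimes\big(a\wedge\bigwedge^{i-1}\R^s\big)\otimes\bigwedge^i\R^s
\]
is an abelian ideal, spanned by elements of $\log\Gamma$ of length $O(|a|)$. The same holds with the last two factors exchanged.

Let $d=\dim\mathfrak g$ and $D=2s+2$, and fix an integer $L>9d(s+2)$. Define $\zeta\in\R^D$ by
\[
\zeta_i=\sum_{l\geq1,\ l\equiv i\bmod D}2^{-L^l},
\]
and let $\zeta^{(j)}$ be obtained by keeping only the terms with $l\leq j$. Write $\zeta=(v,a,a')\in\mathfrak f_1\times\R^s\times\R^s$ and put $X=v\otimes a\otimes a'$.

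The points $\zeta^{(j)}$ and $\zeta^{(j+1)}$ differ in a single coordinate. So at least one of $a,a'$ lies within $O(2^{-L^{j+2}})$ of a vector with denominator $2^{L^j}$. Thus $X$ is at distance $O(2^{-L^{j+2}})$ from one of the ideals above, spanned by elements of length $O(2^{L^j})$. For large $j$ this ideal has the required properties whenever $9dL^j\leq\log_2t\leq9dL^{j+1}$.

It remains to see that $X$ is Diophantine. Let $P\neq0$ be an integer polynomial of degree at most $3$, affine in each variable, with coefficients bounded by $H$. We show that $|P(\zeta)|\geq cH^{-C}$, by induction on the degree. This is clear for constants. Otherwise choose $i$ with $\partial_iP\neq0$. By the inductive hypothesis, for a suitable $C'$ we have $\partial_iP(\zeta^{(j)})\neq0$ as soon as $2^{L^j}\geq C'H^{C'}$. Take the least such $j$ with $j+1\equiv i\bmod D$. Then
\[
P(\zeta^{(j+1)})-P(\zeta^{(j)})=2^{-L^{j+1}}\partial_iP(\zeta^{(j)})\neq0,
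\]
so $P(\zeta^{(l)})\neq0$ for some $l\in\{j,j+1\}$. This number has modulus at least $2^{-3L^l}$ and differs from $P(\zeta)$ by $O(H2^{-L^{l+1}})$. If $C'$ is large, it follows that $|P(\zeta)|\geq\frac122^{-3L^l}$. Finally, $2^{L^l}$ is bounded by a polynomial in $H$, by the minimality of $j$.
\end{proof}

Propositions \ref{prop:ideal} and \ref{prop:step} give part (a) of Theorem \ref{thm:main}, and Propositions \ref{prop:heis} and \ref{prop:exist} give part (b).

\section{Proof of Proposition \ref{prop:exist}}\label{s:constr}

We obtain $X$ as the limiting direction of a random sequence $m_j\in\Z^4$ with $\omega(m_j,m_{j+1})=0$. The orthogonality makes $X$ strongly singular, and the randomness makes it Diophantine.

For a primitive $m\in\Z^4$, let $H_m$ be the orthogonal complement of $m$ and $Jm$, so that $\{v:\omega(m,v)=0\}=\R m\oplus H_m$. The integer points of this hyperplane have covolume $|m|$. Their orthogonal projection to $H_m$ is therefore a lattice $L_m$ of covolume $1$.

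Fix $0<\eps<1/100$ and an integer $Q_0$, large in terms of $\eps$. Put
\[
Q_{j+1}=Q_j^{1+\eps},\quad b_j=Q_j^{\eps^2},\quad r_j=\frac1{b_jQ_j},\quad B_j=r_jQ_{j+1},\quad\sigma_j=\frac{r_{j+1}}{r_j}=r_j^\eps .
\]
We construct primitive vectors $m_j$ such that
\begin{equation}\label{eq:ind}
Q_j\leq|m_j|\leq2Q_j,\qquad|v|\geq1/(2b_j)\ \text{ for all }v\in L_{m_j}\setminus\{0\}.
\end{equation}
Start with $m_0=(Q_0,0,1,0)$, for which $L_{m_0}=\Z^2$. Given $m_j$, choose $v_j$ uniformly at random among the primitive vectors of $L_{m_j}$ with $B_j\leq|v_j|\leq2B_j$. There is a unique $a_j\in\R$ such that
\[
m_{j+1}:=a_jm_j+v_j\in\Z^4,\qquad Q_{j+1}\leq a_j|m_j|<Q_{j+1}+|m_j| .
\]
Then $\omega(m_j,m_{j+1})=0$ and $Q_{j+1}\leq|m_{j+1}|\leq Q_{j+1}+O(Q_j)$. The pair $m_j,m_{j+1}$ is part of a basis of $\Z^4$. So $m_{j+1}$ is primitive, and $m_j$ projects to a primitive vector of $L_{m_{j+1}}$, of length $|m_j||v_j|/|m_{j+1}|\in[1/(2b_j),4/b_j]$. In a planar lattice of covolume $1$, a primitive vector of length at most $1$ is a shortest one. This proves \eqref{eq:ind} for $j+1$.

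By \eqref{eq:ind}, $L_{m_j}$ has a fundamental domain of diameter $O(b_j)$. By M\"obius inversion, the number of choices for $v_j$ is $18B_j^2/\pi+O(B_jb_j\log B_j)\geq B_j^2$. Since $b_j/B_j=Q_j^{-\eps+2\eps^2}$ and $Q_0$ is large, conditionally on $m_0,\dots,m_j$ we have
\begin{equation}\label{eq:prob}
\begin{aligned}
&\Prob(v_j\text{ lies in a given disc of radius }b_j)\leq C(b_j/B_j)^2\leq\sigma_j^{2-6\eps},\\
&\Prob(v_j\text{ lies in a given strip of width }b_j)\leq Cb_j/B_j\leq\sigma_j^{1-3\eps}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:limit}
The unit vectors $x_j=m_j/|m_j|$ converge to a strongly singular vector $X$, and
\begin{equation}\label{eq:close}
|X-x_j|\leq3r_j,\qquad|\omega(x_j,X)|\leq9r_jr_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|x_{j+1}-x_j|\leq|v_j|/Q_{j+1}\leq2r_j$ and $r_{j+1}\leq r_j/3$, which gives the first bound. Since $\omega(x_i,x_{i+1})=0$ for all $i$,
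\[
\omega(x_j,X)=\sum_{i>j}\omega(x_j-x_i,\,x_{i+1}-x_i),
\]
which gives the second. For $1/r_j\leq t\leq1/r_{j+1}$ it follows that $\|m_j\|_t\leq18/b_j\leq18\,t^{-\eps^2/2}$.
\end{proof}

For unit vectors $x,y$ write $d(y,x)=\dist(y,\R x)$.

\begin{lemma}\label{lem:frost}
There is $C=C(\eps,Q_0)$ such that, for all unit vectors $y$ and all $\varrho,\delta\in(0,1]$,
\[
\Prob\big(d(y,X)\leq\varrho\big)\leq C\varrho^{2-8\eps},\qquad\Prob\big(|\omega(y,X)|\leq\delta\big)\leq C\delta^{1-6\eps}.
\]
\end{lemma}

\begin{proof}
Suppose $d(y,X)\leq\varrho$, and let $j$ satisfy $r_{j+1}\geq\varrho$. Then $d(y,x_{j+1})\leq4r_{j+1}$. So $x_{j+1}$ is within $O(r_{j+1})$ of $\pm y$, the sign being determined by $x_j$. The projection of $Q_{j+1}x_{j+1}$ to $H_{m_j}$ equals $v_j+O(1)$, and $Q_{j+1}r_{j+1}\leq1$. Hence $v_j$ lies in a disc of radius $O(1)\leq b_j$ which depends only on $y$ and $m_j$. The product of the $\sigma_j$ over these $j$ telescopes, and it is at most $C\varrho^{1-\eps}$ because $r_{j+1}=r_j^{1+\eps}$. The first estimate now follows from \eqref{eq:prob}.

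Next, let $\varrho\geq\sqrt\delta$ and consider the event
\[
E_\varrho=\big\{\varrho/2\leq d(y,X)\leq\varrho,\ |\omega(y,X)|\leq\delta\big\}.
\]
On $E_\varrho$ the conditions just found hold, and there are further ones. Let $j$ satisfy $r_j\leq\varrho/12$ and $r_{j+1}\geq\delta/\varrho$. For $i\in\{j,j+1\}$ we have $\varrho/4\leq d(y,x_i)\leq5\varrho/4$. Splitting $y$ into its components parallel and orthogonal to $x_i$, we get from \eqref{eq:close}
\[
|\omega(y,x_i)|\leq\delta+9r_ir_{i+1}+3r_i\,d(y,x_i)\leq6\varrho r_i .
\]
In particular the component of $y$ along $Jx_j$ is at most $6\varrho r_j$. So the projection $y'$ of $y$ to $H_{m_j}$ has length at least $\varrho/8$. Moreover,
\[
\omega(y',v_j)=\omega(y,m_{j+1})-a_j|m_j|\,\omega(y,x_j)=-Q_{j+1}\,\omega(y,x_j)+O(\varrho).
\]
Thus $v_j$ lies in a strip of width $O(1)\leq b_j$ which depends only on $y$ and $m_j$. The product of the $\sigma_j$ over this second range, which is disjoint from the first, is at most $C(\delta/\varrho)^{1-\eps}\varrho^{-1-\eps}$; this bound also holds if the range is empty. By \eqref{eq:prob},
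\[
\Prob(E_\varrho)\leq C\varrho^{2-8\eps}\big(\delta^{1-\eps}\varrho^{-2}\big)^{1-3\eps}\leq C\delta^{1-4\eps}\varrho^{-2\eps}\leq C\delta^{1-5\eps}.
\]
We sum over dyadic $\varrho\in[\sqrt\delta,1]$ and add $\Prob(d(y,X)\leq\sqrt\delta)\leq C\delta^{1-4\eps}$ to get the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Take $\eps$ so small that $(4+\kappa)(1-6\eps)>4$. By Lemma \ref{lem:frost}, for $l\in\Z^4\setminus\{0\}$ the events $\{\omega(l,X)=0\}$ are null, and the probabilities of the events $\{|\omega(l,X)|\leq|l|^{-3-\kappa}\}$ are summable. So $X$ is almost surely Diophantine of exponent $\kappa$, and it is strongly singular by Lemma \ref{lem:limit}.

By the first estimate of Lemma \ref{lem:frost} and the mass distribution principle, the set in the statement meets the unit sphere in dimension at least $2-8\eps$. It is a cone and $\eps$ is arbitrarily small, so its dimension is at least $3$. Finally, it is invariant under the transvections $v\mapsto v+k\,\omega(m,v)m$, with $k\in\Z$ and $m\in\Z^4\setminus\{0\}$. As $k\to\infty$ they move the line $\R X$ towards $\R m$, which proves density.
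\end{proof}

\section{Proof of Theorem \ref{thm:class}}\label{s:class}

Let $X$ generate a minimal nilflow on $M_n$, and let $\|\cdot\|_R$ be the $L^2$ Sobolev norm of order $R$. Call $f$ \emph{tight} if $\sup_t\mu(|S_tf|>K)\to0$ as $K\to\infty$. Measurable coboundaries are tight. Call a space $\mathcal F$ of smooth functions \emph{uniformly tight} if for every $p>0$ there are $C,R$ such that
\begin{equation}\label{eq:ut}
\mu\big(|S_tf|>C\|f\|_R\big)<p\qquad\text{for all }f\in\mathcal F,\ t\in\R .
\end{equation}
The proof has three steps. Baire's theorem upgrades tightness to uniform tightness (Lemma \ref{lem:baire}). Uniform tightness forces $X$ to be strongly singular (Lemmas \ref{lem:weak} and \ref{lem:lower}). A function which is not tight produces mixing (Lemmas \ref{lem:growth} and \ref{lem:mix}).

\begin{lemma}\label{lem:baire}
Let $\mathcal F$ be a closed real subspace of $C^\infty(M_n,\C)$ in which the tight functions are not meagre. Then $\mathcal F$ is uniformly tight.
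\end{lemma}

\begin{proof}
The sets $\mathcal F_K=\{f\in\mathcal F:\mu(|S_tf|>K)\leq p/3\text{ for all }t\}$, $K\in\mathbb N$, are closed and cover the tight functions. So one of them has an interior point. Then $\mathcal F_K-\mathcal F_K$ contains a ball $\{\|f\|_R\leq c\}$ of $\mathcal F$, on which $\mu(|S_tf|>2K)\leq2p/3$. We conclude by homogeneity.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $0<\eps<1$. Suppose that for all large $T$ there is $m\in\Z^{2n}\setminus\{0\}$ with
\begin{equation}\label{eq:box}
|m|\leq T,\qquad\dist(m,\R X)\leq T^{-\eps},\qquad|\omega(m,X)|\leq1/(4T).
\end{equation}
Then $X$ is strongly singular.
\end{lemma}

\begin{proof}
Let $c=\eps/10$, and assume that $t$ is large and $\|m\|_t>t^{-c}$ for all non-zero integer vectors $m$. Choose $I$ with $t^{2c}\leq2^I<2t^{2c}$. For $|i|\leq I$ let $m_i$ satisfy \eqref{eq:box} with $T=2^it$. Write $m_i=q_iX+w_i$ with $w_i\perp X$, and set $p_i=(q_i/t,\ t\,\omega(m_i,X))\in\R^2$. Then $|w_i|\leq t^{-5c}$, and consequently $|p_i|\geq t^{-c}/2$. We have
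\[
\omega(m_i,m_{i+1})=\omega(w_i,w_{i+1})-\det(p_i,p_{i+1}),\qquad|\det(p_i,p_{i+1})|\leq\tfrac18+\tfrac12 .
\]
The left-hand side is an integer, so it vanishes, and $|\det(p_i,p_{i+1})|\leq t^{-10c}$. The angle between the lines $\R p_{-I}$ and $\R p_I$ is therefore $O(t^{-8c}\log t)$. But the first coordinate of $p_{-I}$ and the second coordinate of $p_I$ have modulus at most $t^{-2c}$. So these lines are within $O(t^{-c})$ of two different coordinate axes, a contradiction.
\end{proof}

In the next lemma we test \eqref{eq:ut} on a random function, as in the proof of Stein's maximal principle \cite{Stein}.

\begin{lemma}\label{lem:lower}
If $C_1^\infty$ is uniformly tight, then $X$ is strongly singular.
\end{lemma}

\begin{proof}
Let $L^2_1$ be the closure of $C_1^\infty$ in $L^2(\mu)$, and write $x\cdot y=x(y,0)$ for $y\in V$. For fixed $x$, the map which sends $F$ to $y\mapsto F(x\cdot y)$ is unitary from $L^2_1$ onto $L^2([0,1)^{2n})$. By \eqref{eq:lattice},
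\[
F(x\cdot(y+m))=e\big(\theta_m(x)-\tfrac12\omega(m,y)\big)F(x\cdot y),\qquad m\in\Z^{2n}.
\]
By unfolding, for $\Psi\in C_c(V)$ the functional $F\mapsto\int_V\Psi(y)F(x\cdot y)\diff y$ on $L^2_1$ has squared norm
\begin{equation}\label{eq:unfold}
\sum_{m\in\Z^{2n}}c_m\,e(\theta_m(x)),\qquad c_m=\int_V\Psi(y+m)\overline{\Psi(y)}\,e\big(-\tfrac12\omega(m,y)\big)\diff y .
\end{equation}

Fix a smooth radial function $\psi_0\geq0$, not identically zero, supported in the unit ball of $V$. For $\rho\leq1/4$ put $\psi(v)=\psi_0(v/\rho)$ and $PF(x)=\int\psi(v)F(x\cdot v)\diff v$. Let $(F_i)$ be an orthonormal basis of $L^2_1$, let $(\xi_i)$ be independent standard complex Gaussians, and set $f=\sum_i\xi_iPF_i$. A derivative of order at most $R$ of $PF$ is given by the same formula, with a kernel of size $O(\rho^{-R})$ and the same support. By \eqref{eq:unfold},
\begin{equation}\label{eq:sob}
\mathbb E\|f\|_R^2\leq C_R\,\rho^{-2R}.
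\end{equation}
In particular $f\in C^\infty_1$ almost surely.

For fixed $x$ and $t\geq1$, the variable $S_tf(x)$ is a centred complex Gaussian. Its variance $\mathcal V(x)$ is given by \eqref{eq:unfold} with $\Psi(y)=\int_0^t\psi(y-\tau X)\,e(\frac\tau2\omega(X,y))\diff\tau$. A change of variables gives
\[
c_m=\int_\R\int_V\psi(v)\,\psi(v+m-aX)\,e\big(\tfrac a2\omega(X,v+m)-\tfrac12\omega(m,v)\big)\int_{J_a}e(\tau\,\omega(X,m))\diff\tau\diff v\diff a,
\]
where $J_a=[0,t]\cap[-a,t-a]$. Hence $c_m=0$ unless $m$ is within $2\rho$ of the segment $[-t,t]X$. Since the phase is at most $\rho^2$ when $m=0$, we also get
\[
c_0\geq c\,t\rho^{2n+1},\qquad|c_m|\leq C\,t\rho^{2n+1}\min\big\{1,\,|t\,\omega(m,X)|^{-1}\big\},
\]
with constants depending only on $n$ and $\psi_0$.

Assume that $X$ is not strongly singular, and let $0<\eps<1$. By Lemma \ref{lem:weak} there are arbitrarily large $T$ for which \eqref{eq:box} has no non-zero solution. Take $t=T/4$ and $\rho=T^{-\eps}/4$. The difference of two vectors with $c_m\neq0$ satisfies the first two inequalities in \eqref{eq:box}. So the corresponding numbers $t\,\omega(m,X)$ are $\frac1{16}$-separated, and
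\[
\int\mathcal V\diff\mu=c_0,\qquad\int\mathcal V^2\diff\mu=\sum_m|c_m|^2\leq Cc_0^2 .
\]
By the Paley--Zygmund inequality, $\mu(\mathcal V\geq c_0/2)\geq6p$, where $p>0$ does not depend on $\eps$ or $T$.

A centred complex Gaussian exceeds its standard deviation in modulus with probability $1/e>1/3$. Hence $\mathbb E\,\mu(|S_tf|^2\geq c_0/2)\geq2p$, and with probability at least $p$ we have
\begin{equation}\label{eq:large}
\mu\big(|S_tf|^2\geq c_0/2\big)\geq p .
\end{equation}
Let $R$ be given by \eqref{eq:ut} for this $p$. By \eqref{eq:sob} and Markov's inequality, some realization of $f$ satisfies both \eqref{eq:large} and $\|f\|_R^2\leq C\rho^{-2R}$. Comparing with \eqref{eq:ut}, we get $t\rho^{2n+1}\leq C\rho^{-2R}$ with $C$ independent of $T$. This is false for large $T$ if we choose $\eps<1/(2R+2n+1)$.
\end{proof}

The last two lemmas are a special case of the arguments of \cite{AFU,AFRU}, with the integration by parts of \cite{FU,Rav}. We include the proofs, which are short for a single central frequency.

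\begin{lemma}\label{lem:growth}
If $f\in C_1^\infty$ is not tight, then $|S_tf|\to\infty$ in measure as $t\to\infty$.
\end{lemma}

\begin{proof}
The skew-product $(x,\zeta)\mapsto(\varphi^X_tx,\zeta+S_tf(x))$ on $M_n\times\C$ has no invariant set of finite positive measure. Indeed, by ergodicity almost every fibre of such a set would have the same positive area. The smallest medians of $\re\zeta$ and $\im\zeta$ on the fibres would define a function $u$ with $S_tf=u\circ\varphi^X_t-u$ almost everywhere for each $t$, and $f$ would be tight. So there is no non-zero invariant function in $L^2$. Apply von Neumann's theorem to the indicator function of $M_n\times\{|\zeta|\leq2K\}$. It follows that, for every $K$, the Ces\`aro averages of $a\mapsto\mu(|S_af|\leq K)$ tend to $0$.

Fix $K,\delta>0$ and let $E_t=\{|S_tf|\leq K\}$. The set $\mathcal G$ of $a>0$ with $\mu(|S_af|\leq K/\delta)<\delta$ has density one. Let $a\in\mathcal G$. If $x\in E_t\cap\varphi^X_{-a}E_t$, the cocycle identity gives
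\begin{equation}\label{eq:dec}
|S_af(\varphi^X_tx)-S_af(x)|\leq2K .
\end{equation}
Choose $W\in V$ with $\omega(W,X)=1$ and put $x_r=\varphi^W_{r/t}(x)$. By \eqref{eq:shear}, uniformly in $x$ and $r\in[0,1]$,
\[
S_af(\varphi^X_tx_r)-S_af(x_r)=e(r)S_af(\varphi^X_tx)-S_af(x)+o(1)\qquad\text{as }t\to\infty .
\]
A disc of radius $3K$ contains at most a proportion $3\delta$ of a circle of radius larger than $K/\delta$. Averaging over $r$, we see that for large $t$ the set where \eqref{eq:dec} holds has measure at most $4\delta$.

Given $N$, choose $a_1<\dots<a_N$ with all differences in $\mathcal G$. For large $t$ the sets $\varphi^X_{-a_i}E_t$ have pairwise intersections of measure at most $4\delta$. Hence $\limsup_t\mu(E_t)\leq1/N+2N\delta$. Let $\delta\to0$ and then $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem:mix}
If $f\in C_1^\infty$ is not tight and $\|f\|_\infty\leq1/4$, then the time-change given by $\alpha=1+\re f$ is mixing.
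\end{lemma}

\begin{proof}
Write $\widetilde h_t(x)=\varphi^X_{\tau(x)}(x)$ and $B(x)=S_{\tau(x)}f(x)$, so that $\tau+\re B=t$. If $|B|\leq K$, then $|\tau-t|\leq K$ and $|S_tf|\leq2K$. By Lemma \ref{lem:growth}, $|B|\to\infty$ in measure as $t\to\infty$.

Let $b=(Z\tau)\,\alpha\circ\widetilde h_t$. Differentiating along $Z$, we find for every smooth $u$
\begin{equation}\label{eq:push}
\begin{gathered}
ZB=2\pi iB+b\,(f/\alpha)\circ\widetilde h_t,\qquad b=2\pi\im B,\\
Z(u\circ\widetilde h_t)=(Zu)\circ\widetilde h_t+b\,(Xu/\alpha)\circ\widetilde h_t .
\end{gathered}
\end{equation}
Since $|f/\alpha|\leq1/3$, we have $|ZB-2\pi iB|\leq\frac{2\pi}3|B|$. On each central circle, therefore, either $B$ vanishes identically, or it never vanishes and its argument increases with speed between $4\pi/3$ and $8\pi/3$. Consequently $\mu(B\neq0,\ |b|\leq\delta|B|)\leq C\delta$ for all $\delta>0$.

Put $N=(1+|B|^2)^{3/4}$ and $\beta=b/(b^2+N)$. From $|Zb|\leq CN^{2/3}$ and $|ZN|\leq CN$ we get $|\beta|+|Z\beta|\leq CN^{-1/3}$. The functions $\beta$, $Z\beta$ and $1-b\beta=N/(b^2+N)$ are thus uniformly bounded and tend to $0$ in measure. Let $u,w$ be smooth and $F=Xu/\alpha$. By \eqref{eq:push} and an integration by parts,
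\[
\int(F\circ\widetilde h_t)\,w\diff\mu=\int\Big[(1-b\beta)\,w\,F\circ\widetilde h_t-Z(\beta w)\,u\circ\widetilde h_t-\beta w\,(Zu)\circ\widetilde h_t\Big]\diff\mu\longrightarrow0 .
\]
By ergodicity, the functions $Xu/\alpha$ are dense among the functions of zero average in $L^2(\alpha\mu)$. This proves mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $X$ is Diophantine and strongly singular, all smooth time-changes are measurably trivial by Proposition \ref{prop:heis}. Conversely, suppose that the measurably trivial time-changes are not meagre. By Lemma \ref{lem:baire}, the space of real smooth functions of zero average is uniformly tight, and hence so is its complexification. Lemma \ref{lem:lower} shows that $X$ is strongly singular. Moreover, for $m\neq0$ and $t=1/(2|\omega(m,X)|)$, the function $|S_te(\theta_m)|$ is constant and equal to $1/(\pi|\omega(m,X)|)$. So \eqref{eq:ut} with $p=1/2$ gives $|\omega(m,X)|\geq c|m|^{-R}$, and $X$ is Diophantine. This proves (a).

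If $X$ is not strongly singular, Lemmas \ref{lem:baire} and \ref{lem:lower} provide $f\in C_1^\infty$ which is not tight. Lemma \ref{lem:mix} applies to $\eps f$ for all small $\eps>0$, which proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH} L.~Auslander, L.~Green and F.~Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton Univ. Press, 1963.

\bibitem{AFRU} A.~Avila, G.~Forni, D.~Ravotti and C.~Ulcigrai, Mixing for smooth time-changes of general nilflows, \emph{Adv. Math.} 385 (2021); arXiv:1905.11628.

\bibitem{AFU} A.~Avila, G.~Forni and C.~Ulcigrai, Mixing for time-changes of Heisenberg nilflows, \emph{J. Differential Geom.} 89 (2011), 369--410; arXiv:1003.4636.

\bibitem{CF} S.~Cosentino and L.~Flaminio, Equidistribution for higher-rank Abelian actions on Heisenberg nilmanifolds, \emph{J. Mod. Dyn.} 9 (2015), 305--353.

\bibitem{Dani} S.~G.~Dani, Divergent trajectories of flows on homogeneous spaces and Diophantine approximation, \emph{J. Reine Angew. Math.} 359 (1985), 55--89.

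\bibitem{Fay} B.~Fayad, Analytic mixing reparametrizations of irrational flows, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 437--468.

\bibitem{FF2} L.~Flaminio and G.~Forni, Equidistribution of nilflows and applications to theta sums, \emph{Ergodic Theory Dynam. Systems} 26 (2006), 409--433.

\bibitem{FF} L.~Flaminio and G.~Forni, On the cohomological equation for nilflows, \emph{J. Mod. Dyn.} 1 (2007), 37--60.

\bibitem{FK} G.~Forni and A.~Kanigowski, Time-changes of Heisenberg nilflows, \emph{Ast\'erisque} 416 (2020); arXiv:1711.05543.

\bibitem{FU} G.~Forni and C.~Ulcigrai, Time-changes of horocycle flows, \emph{J. Mod. Dyn.} 6 (2012), 251--273.

\bibitem{Kat} A.~Katok, \emph{Combinatorial constructions in ergodic theory and dynamics}, University Lecture Series 30, Amer. Math. Soc., 2003.

\bibitem{Khi} A.~Khintchine, \"Uber eine Klasse linearer diophantischer Approximationen, \emph{Rend. Circ. Mat. Palermo} 50 (1926), 170--195.

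\bibitem{KMW} D.~Kleinbock, N.~Moshchevitin and B.~Weiss, Singular vectors on manifolds and fractals, arXiv:1912.13070.

\bibitem{Kol} A.~N.~Kolmogorov, On dynamical systems with an integral invariant on the torus, \emph{Dokl. Akad. Nauk SSSR} 93 (1953), 763--766.

\bibitem{Mar} B.~Marcus, Ergodic properties of horocycle flows for surfaces of negative curvature, \emph{Ann. of Math.} 105 (1977), 81--105.

\bibitem{MW} J.~Marklof and M.~Welsh, Bounds for theta sums in higher rank I, arXiv:2108.01040.

\bibitem{Rav2} D.~Ravotti, Mixing for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows, \emph{Ergodic Theory Dynam. Systems} 39 (2019), 3407--3436.

\bibitem{Rav} D.~Ravotti, Parabolic perturbations of unipotent flows on compact quotients of $\mathrm{SL}(3,\R)$, \emph{Comm. Math. Phys.} 371 (2019); arXiv:1711.04821.

\bibitem{Stein} E.~M.~Stein, On limits of sequences of operators, \emph{Ann. of Math.} 74 (1961), 140--170.

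\end{thebibliography}

\end{document}
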